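\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cF{{\mathcal F}}
\newcommand\cI{{\mathcal I}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\cV{{\mathcal V}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\fB{{\mathfrak B}}
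\newcommand\fg{{\mathfrak g}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fS{{\mathfrak S}}
\newcommand\Nilp{{\mathrm{Nilp}}}
\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Dmod{Dmod}
\DeclareMathOperator\Qcoh{Qcoh}
\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\IndCoh{IndCoh}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Fun{Fun}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Av{Av}
\DeclareMathOperator\CT{CT}
\DeclareMathOperator\co{coeff}
\DeclareMathOperator\res{res}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\diag{diag}

\begin{document}

\title[The Langlands correspondence with Iwahori ramification]
{The categorical Langlands correspondence for $GL(n)$ with Iwahori ramification}
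\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Geometric Langlands conjecture; Logarithmic connections;
Parabolic bundles; Whittaker coefficients.}

\begin{abstract}
We study rank $n$ bundles with complete flags at finitely many points of a complex projective curve. We prove that the derived category of $D$-modules on their moduli stack is equivalent to the category of ind-coherent sheaves with nilpotent singular support on the stack of parabolic logarithmic connections with nilpotent residues. The rank, the genus, and the number of points are arbitrary, and reducible connections are included. This is the de Rham categorical Langlands conjecture for $GL(n)$ with Iwahori ramification.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth connected complex projective curve $X$ and a non-empty finite subset $S\subset X$. The \emph{categorical Langlands conjecture with Iwahori ramification} compares two categories. One is the derived category of $D$-modules on the stack of rank $n$ bundles on $X$ with complete flags at the points of $S$. The other is a version of the derived category of $O$-modules on the stack of rank $n$ connections with simple poles on $S$, equipped with flags for which the residues are strictly triangular. See \cite{Fr,N2} for the background. In this paper we prove the conjecture for all $n$, $X$, and $S$ (Theorem~\ref{Main}).

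Ramified equivalences of this kind were known in few cases. Arinkin \cite{Ar} treated rank two connections on $\mathbb P^1$ with four simple poles. Arinkin and Fedorov \cite{AF} allowed the poles to merge, and proposed to go on to divisors of higher degree and to curves of higher genus. For five poles there are partial results of Matsubara \cite{Ma}. In these papers the residues are generic, so all connections are irreducible and the moduli stack is smooth. Nilpotent residues are the opposite extreme: the stack is singular and derived, and quasi-coherent sheaves have to be replaced by the ind-coherent sheaves of \cite{AG}. For two points on $\mathbb P^1$ the conjecture amounts to Bezrukavnikov's description of the affine Hecke category \cite{Bez,CD}. For three points and rank two, its Betti analogue is due to Nadler and Yun \cite{NY}. Individual Hecke eigensheaves were constructed in \cite{Dr,He,Fae}.

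The unramified conjecture has been proved by Gaitsgory, Raskin, and their collaborators \cite{GLC}. F\ae rgeman \cite{Fae} and Nam \cite{N1,N2} have carried the first steps of that proof over to the Iwahori level. This leads to a functor, which was conjectured to be an equivalence. Our argument takes a different route. It does not use the unramified theorem, and it does not compare Eisenstein series or constant terms with their spectral counterparts.

The proof has three stages. First we replace the flags by a Whittaker equivariance condition at $S$. Then the Drinfeld--Laumon chain of Fourier transforms (see \cite{FGV2}) never meets the zero section, even for reducible connections. Combined with Lysenko's Rankin--Selberg method \cite{Ly}, which also underlies \cite{Ar,AF}, this embeds the Whittaker category into a category of $O$-modules. The idea of using a fully faithful functor of Whittaker coefficients comes from \cite{G2,Be1}. We show that the embedding is an equivalence by deforming the connection. At the second stage the local theorems of \cite{AB,Bez,CD,DT} bring us back to parabolic bundles, but only modulo the $D$-modules that have no Whittaker coefficients.

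At the last stage we recover the whole category by identifying compact $D$-modules with coherent complexes. The main observation is that the normal bundle of our moduli stack in a smooth ambient stack has only non-negative weights. As a result, a coherent complex has a resolution by perfect complexes whose constant terms vanish in a uniform range of degrees.

\begin{remark*}
We consider only simple poles with nilpotent residues, so the theorems of \cite{Ar,AF} are not special cases of ours.
\end{remark*}

\subsection{Conventions}
Categories are DG categories over $\C$, and all functors and fiber products are derived. Functors between cocomplete categories are continuous, unless they are introduced as right adjoints. The adjoints of $\Phi$ are denoted by $\Phi^L$ and $\Phi^R$. For $D$-modules we use $!$-inverse images, which are often omitted from the notation, and $*$-direct images. The direct image from $Z$ to a point is denoted by $\int_Z$. The sign $\approx$ means an isomorphism up to a cohomological shift.

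A $D$-module or a quasi-coherent complex vanishes if its fibers at all field-valued points do. Our constructions commute with extension of scalars, and the algebraic closure of a finitely generated extension of $\C$ is isomorphic to $\C$. We therefore extend scalars without comment and treat all points as complex points.

\section{Main Results}
Put $U:=X-S$ and $\Omega:=\Omega_X$, and fix $x_0\in U$ and $x_1\in S$. Let $G=GL(n)$; we identify it with its dual group. Let $B\supset N$ be the upper triangular subgroup and its unipotent radical, and let $\fg\supset\fb\supset\fn$ be the Lie algebras.

\subsection{Moduli stacks}\label{STACKS}
A \emph{parabolic bundle} is a rank $n$ bundle $L$ on $X$ with a complete flag in $L_x$ for each $x\in S$. Let $\Bun$ be the stack of parabolic bundles, and put $\cC:=\Dmod(\Bun)$.

A \emph{connection} is a rank $n$ bundle $E$ of degree zero together with $\nabla:E\to E\otimes\Omega(S)$. Suppose the residues are nilpotent. Then an invariant subbundle has degree zero, so no proper step of the Harder--Narasimhan filtration is invariant, and consecutive slopes differ by at most $\deg\Omega(S)$. Also, there are no non-zero horizontal endomorphisms vanishing on $S$, so by duality $(E,\nabla)$ is unobstructed. We can therefore fix a smooth quasi-compact open substack $\cN$ of the stack of connections that contains all connections with nilpotent residues.

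Consider the maps $\res:\cN\to(\fg/G)^S$ and $q:(\fn/B)^S\to(\fg/G)^S$. Let $\cN_0\subset\cN$ be the preimage of the product of nilpotent cones, and put
\[
\cM:=\cN\times_{(\fg/G)^S}(\fn/B)^S,\qquad p:\cM\to\cN.
\]
For $\mu\in(\Z^n)^S$ we have a line bundle $O(\mu):=\bigotimes_{x,i}(\gr_iE_x)^{\otimes-\mu_{x,i}}$ on $(\fn/B)^S$ and on $\cM$, where $\gr_1E_x$ is the line of the flag.

Let $\cF\to\cN$ be the bundle of flags at $S$. The embedding $\iota:\cM\to\cF$ is the zero locus of a section of the bundle $\cV:=\bigoplus_{x\in S}\End(E_x)/\fn_x$. Note that
\begin{equation}\label{weights}
\text{$\cV$ is filtered by line bundles $O$ and $O(\alpha)$, where $\alpha$ is a positive root.}
\end{equation}
In particular, $\cM$ is a global complete intersection. The singular support \cite{AG} of a coherent complex on $\cM$ lies in the space of horizontal endomorphisms of $E$ that preserve the flags. Let $\Coh_\Nilp(\cM)$ consist of the complexes whose singular support contains only nilpotent endomorphisms. Its ind-completion is $\IndCoh_\Nilp(\cM)$, see \cite[Section~9]{AG}. The diagonal entries of an endomorphism at $x_1$ give classes $u_1,\dots,u_n\in HH^2(\cM)$, and a coherent complex lies in $\Coh_\Nilp(\cM)$ if and only if all $u_j$ act on it nilpotently.

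\subsection{The Langlands correspondence}\label{HECKE}
Let $\cS$ be a dualizable symmetric monoidal category. Following \cite[Section~8]{AGKRRV}, there is a symmetric monoidal category $R(\cS)$ such that tensor functors $R(\cS)\to\cT$ are the same as tensor functors $\Rep(G)\to\cT\otimes\cS$. An action of $R(\cS)$ on $\cC$ is a family of monoidal functors $\Rep(G)^{\otimes I}\to\End(\cC)\otimes\cS^{\otimes I}$, natural in the finite set $I$.

The Hecke functors $H_V:\cC\to\cC\otimes\Dmod(U)$ form an action of $R_U:=R(\Dmod(U))$. We write $H$ for the functor of the standard representation. The fiber of $H(c)$ at $(L,y)$ is, up to a shift, the integral of $c$ over all $L'\supset L$ with $L'/L\simeq O_y$. The critical twist is removed by choosing a square root of $\Omega$. On the other side, the universal connection gives a tensor functor $R_U\to\Qcoh(\cN)$.

For a relative position $w$ at the points of $S$, let $T_w$ be the corresponding costandard functor. Thus $T_w(c)$ at $L$ is, up to a shift, the integral of $c$ over all $L'$ in position $w$ to $L$. These functors are invertible. We say that $L'$ is in position $\mu$ if near each $x\in S$, with local coordinate $z$, there is a basis $e_i$ of $L$ adapted to the flag such that $z^{\mu_{x,i}}e_i$ is an adapted basis of $L'$. The \emph{Wakimoto functors} are defined by $J_\mu=T_\mu$ for $\mu_{x,1}\ge\dots\ge\mu_{x,n}$ and by $J_{\mu+\mu'}=J_\mu J_{\mu'}$.

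\begin{Theorem}\label{Main}
There is an $R_U$-linear equivalence
\[
\Dmod(\Bun)\simeq\IndCoh_\Nilp(\cM).
\]
It takes $J_\mu$ to the tensor product with $O(\mu)$, and the Whittaker sheaf $P$ of Section~\ref{WHIT} to $O_\cM$.
\end{Theorem}

The following consequence was conjectured by Frenkel and Gaitsgory, see \cite[Section~9]{Fr}.

\begin{Corollary}\label{Eigen}
Let $\sigma$ be an irreducible connection with nilpotent residues. The category of Hecke eigensheaves on $\Bun$ with eigenvalue $\sigma$ is equivalent to the category of quasi-coherent sheaves on the product of the derived Springer fibers of the residues of $\sigma$.
\end{Corollary}

\subsection{The Whittaker category}\label{WHIT}
A \emph{frame} of a sheaf that is locally free near $S$ is a basis of its fiber at each point of $S$. The line bundles $A_i:=\Omega(S)^{\otimes(n-i)}$ are framed by the residue. Let $\fB^0$ be the stack of framed bundles $V$ with a complete flag of subbundles adapted to the frame, and with identifications $V_i/V_{i-1}=A_i$ of framed bundles. The sum of the extension classes in $\Ext^1(A_{i+1},A_i(-S))=\C$ is a function $\Psi$ on $\fB^0$. The group $N^S$ acts on frames, and it changes $\Psi$ by a non-degenerate character.

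Let $\cC^\psi$ be the category of $D$-modules on the stack of framed rank $n$ bundles that are $N^S$-equivariant against the opposite character. For $c\in\cC^\psi$ put
\[
\co(c):=\int_{\fB^0}c\otimes\exp\Psi.
\]
A frame defines a flag, spanned by its last vectors. Inverse image followed by averaging gives a functor $\Av:\cC\to\cC^\psi$. Let $\cC^\psi_u\subset\cC^\psi$ be the subcategory generated by its image under colimits. The functor $\co\circ\Av$ is corepresented by the \emph{Whittaker sheaf} $P\in\cC$, which is a shift of the $!$-direct image of $\exp(-\Psi)$ from $\fB^0$.

Let $\cI$ be the Iwahori--Whittaker category of the affine flag variety, and let $\cZ$ be the unipotent block of the bi-Iwahori--Whittaker category; in both cases we take the tensor product over $x\in S$. An object $m\in\cI$ gives a functor $m*-:\cC\to\cC^\psi_u$, and $\Av$ is given by the basic object of $\cI$. The category $\cZ$ acts on $\cI$ and on $\cC^\psi_u$, and the functors $T_w$ act on $\cI$ on the right. All these convolutions are associative and commute with $R_U$. We shall use the following known local results.

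\begin{Proposition}\label{Local}
{\rm(a)} The functor $\Av:\cC\to\cC_u^\psi$ has continuous adjoints $\Av^L\approx\Av^R$. A submodule of a $D$-module lying in $\cC^\psi_u$ lies in $\cC^\psi_u$.

{\rm(b)} The monoidal category $\cZ$ is equivalent to the category of quasi-coherent sheaves on $(\fg/G)^S$ supported on nilpotent elements. The $\cZ$-module $\cI$ is equivalent to $\Qcoh((\fn/B)^S)$. Here $\Av$ goes to $O$, and $J_\mu$ acts as the tensor product with $O(\mu)$.

{\rm(c)} At each $x\in S$, the bundle $V\otimes O$ on $\fg/G$ acts by Gaitsgory's central functor $Z_V$, compatibly with tensor products. Its tautological endomorphism acts as the logarithm of monodromy.
\end{Proposition}

Part (a) holds because averaging from $\cC^\psi$ along the opposite unipotent group is clean, exact, and conservative, and $\cC_u^\psi$ is the preimage of the unipotently monodromic objects; see \cite{BBM} and \cite[Section~5.3]{CD}. Part (b) is \cite{AB} and \cite[Theorem~A]{CD}, the latter being deduced from \cite{Bez}. Part (c) is how the equivalences are built from \cite{G1} in \cite{Bez,DT}. (The paper \cite{DT} uses Betti sheaves, which give the same unipotent blocks. The two opposite conventions for $J_\mu$ are conjugate by $T_{w_0}$, so (b) holds for either.)

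\subsection{The plan of proof of Theorem~\ref{Main}}\label{PLAN}
Let $\cB$ be the category of quasi-coherent sheaves on $\cN$ supported on $\cN_0$. It is a symmetric monoidal quotient of $\Qcoh(\cN)$. Its compact objects are the perfect complexes supported on $\cN_0$.

\begin{Theorem}\label{Action}
The functor $R_U\to\cB$ is an epimorphism of symmetric monoidal categories. The actions of $R_U$ on $\cC$ and on $\cC^\psi_u$ factor through $\cB$.
\end{Theorem}

The first claim means that $R_U$-linear functors between $\cB$-modules are the same as $\cB$-linear ones. For $\cC$, the second claim is a weak form of F\ae rgeman's spectral decomposition \cite{Fae}. His proof assumes a factorizable Satake functor with tame ramification. In Section~\ref{SPECTRAL} we give a proof that does not need it.

Since $\Qcoh(\cN)$ is rigid, a $\Qcoh(\cN)$-linear functor to $\Qcoh(\cN)$ is the same as its composition with $R\Gamma$. So there is a unique linear functor $\Phi^\psi:\cC_u^\psi\to\cB$ with $R\Gamma\circ\Phi^\psi=\co$.

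\begin{Theorem}\label{WhitTh}
The functor $\Phi^\psi$ is an equivalence. It identifies the action of $\cZ$ with the action through $\res^*$.
\end{Theorem}

This is proved in Section~\ref{SECOND}. By \cite{BFN}, the formula $F\mapsto(m\mapsto p_*(m\otimes F))$ identifies $\Qcoh(\cM)$ with $\Fun_\cZ(\cI,\cB)$. We can therefore define a $\Qcoh(\cN)$-linear functor $\Phi:\cC\to\Qcoh(\cM)$ by
\begin{equation}\label{defPhi}
p_*(m\otimes\Phi(c))=\Phi^\psi(m*c),\qquad m\in\cI.
\end{equation}
The functors $T_w$ act on $\Qcoh(\cM)$ through their action on $\cI$, and $\Phi$ commutes with them. In particular, $\Phi(J_\mu c)=O(\mu)\otimes\Phi(c)$.

\begin{Theorem}\label{CompactTh}
The functor $\Phi$ has a fully faithful left adjoint. It restricts to an equivalence between the category of compact objects of $\cC$ and $\Coh_\Nilp(\cM)$.
\end{Theorem}

This is proved in Section~\ref{COMPACT}.

\begin{proof}[Proof of Theorem~\ref{Main} and Corollary~\ref{Eigen}]
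The category $\cC$ is compactly generated (\cite{N1}, or Corollary~\ref{Trunc} below). The ind-completion of the equivalence of Theorem~\ref{CompactTh} is linear over $\Qcoh(\cN)$, hence over $R_U$. By \eqref{defPhi} we have $\Hom(P,c)=R\Gamma(\Phi(c))$. Thus $P=\Phi^L(O_\cM)$ and $\Phi(P)=O_\cM$.

By Theorem~\ref{Action}, the category of eigensheaves is the fiber of $\cC$ over $\sigma\in\cN$. Irreducible connections form an open subset of $\cN_0$ and have no non-zero nilpotent endomorphisms. Over this subset $\IndCoh_\Nilp=\Qcoh$, so the fiber is $\Qcoh(\cM\times_\cN\sigma)$.
\end{proof}

\section{First orthogonality relation}\label{FIRST}
In this section we show that a Whittaker $D$-module can be recovered, together with its morphisms, from its Whittaker coefficients.

\subsection{Fourier expansion}
A vector stack is locally a quotient $[V_1/V_0]$ of vector bundles. The Fourier transform identifies $D$-modules on it with $D$-modules on $\ker(V_1^*\to V_0^*)$, and it is exact up to a shift.

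Let $\ell_1,\dots,\ell_k$ be framed line bundles, and let $M$ be a framed bundle of rank $n-k$. Denote by $\fB(\ell_\bullet,M)$ the stack of framed bundles $L$ with a flag $L_1\subset\dots\subset L_k$ adapted to the frame, and with framed identifications $L_i/L_{i-1}=\ell_i$, $L/L_k=M$. This is a tower of vector stacks. The dual of $\Ext^1(\ell_{i+1},\ell_i(-S))$ is $\Hom(\ell_i,\ell_{i+1}\otimes\Omega(S))$. So a collection of maps $s_i:\ell_i\to\ell_{i+1}\otimes\Omega(S)$, $i<k$, defines a function $\Psi_s$ on $\fB(\ell_\bullet,M)$.

For a sequence $\lambda=(\lambda_1,\dots,\lambda_n)$ of divisors on $U$, put $\fB^\lambda:=\fB(A_1(\lambda_1),\dots,A_n(\lambda_n))$. If $\lambda_1\le\dots\le\lambda_n$, the natural maps $s_i$ give a function $\Psi$, and we put $\co_\lambda(K):=\int_{\fB^\lambda}K\otimes\exp\Psi$.

\begin{Lemma}\label{Expansion}
Fix $\ell_1$. Let $K$ be a $D$-module on the stack of framed bundles containing $\ell_1$ as a framed subbundle, and suppose that its fiber at $L$ is not zero. Then there are a flag $\ell_1=L_1\subset\dots\subset L_k\subset L$ with $1\le k\le n$, a change of frame $g\in G^S$ that adapts the frame to this flag, and non-zero maps $s_1,\dots,s_{k-1}$ such that
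\begin{equation}\label{nonzero}
\int_{\fB(\gr L)}gK\otimes\exp\Psi_s\ne0.
\end{equation}
If $K$ is Whittaker equivariant, then one can take $k=n$, $g=1$, and $s_i|_S=1$.
\end{Lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Put $M=L/\ell_1$. The Fourier transform of $K|_{\fB(\ell_1,M)}$ has a non-zero fiber at some $s:\ell_1\to M\otimes\Omega(S)$. If $s=0$, take $k=1$. Otherwise $s$ generates a line subbundle $\ell_2\subset M$, and we adapt the frame to it. Now let $M'$ vary among framed bundles containing $\ell_2$. The integrals of $K\otimes\exp(s)$ over $\fB(\ell_1,M')$ form a $D$-module whose fiber at $M$ is not zero, and we apply the inductive hypothesis to it.

If $K$ is equivariant under the first row of $N^S$, its Fourier transform is supported on those $s$ whose value on $S$ is the first frame vector of $M$. The new $D$-module is again Whittaker equivariant.
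\end{proof}

\subsection{Coefficients of parabolic $D$-modules}
Near $x\in S$, view a parabolic bundle as a chain of lattices $L^j\subset L^{j+1}$, $j\in\Z$, with $L^n=L$ and $L^{j+n}=L^j(x)$. For each $x$ choose integers $\nu_1,\dots,\nu_n$ that are distinct modulo $n$. Let $\fB^{\lambda,\nu}$ be the stack of parabolic bundles with a complete flag of subbundles such that $\gr_iL=A_i(\lambda_i)$ on $U$ and
\[
\gr_iL^j=A_i\bigl(\lfloor(j-\nu_i)/n\rfloor x\bigr)\quad\text{near }x.
\]
The function $\Psi$ is defined on this stack exactly when the local parabolic homomorphisms $\gr_{i+1}\to\gr_i$ are regular 1-forms. This means that $\lambda_1\le\dots\le\lambda_n$ and $\nu_1>\dots>\nu_n$. In this case we put $\co_{\lambda,\nu}(c):=\int_{\fB^{\lambda,\nu}}c\otimes\exp\Psi$ for $c\in\cC$.

\begin{Lemma}\label{ParCoeff}
For every such $\nu$ there is a composition $T$ of functors $T_w$ with $\co_{\lambda,\nu}\approx\co_\lambda\circ\Av\circ T$. It involves only the points of $S$ where $\nu\ne(n,\dots,1)$.
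\end{Lemma}
\begin{proof}
If $\nu=(n,\dots,1)$, the two flags at $x$ are opposite, so $\fB^{\lambda,\nu}=\fB^\lambda$ and $T=1$. Renumbering the chain adds $\pm1$ to all $\nu_i$. Next, let $\nu_i\equiv r$ and $\nu_{i'}\equiv r+1$ modulo $n$, with $i<i'$. Then $L^r/L^{r-1}$ is the line that the flag of subbundles cuts out in $L^{r+1}/L^{r-1}$. A point of $\fB^{\lambda,\nu}$ together with any other line is the same as a point of $\fB^{\lambda,\nu'}$, where $\nu'_i=\nu_i+1$ and $\nu'_{i'}=\nu_{i'}-1$. So $\co_{\lambda,\nu'}\approx\co_{\lambda,\nu}\circ T_r$, where $T_r$ corresponds to the $r$-th simple reflection.

The decreasing sequences $\nu$ correspond to the shortest coset representatives of the finite Weyl group in the extended affine Weyl group. A reduced expression therefore leads to $\nu$ by these two kinds of moves.
\end{proof}

\subsection{Coefficients in families}
Let $\Bun'_d$ be the stack of pairs $(L,s)$, where $L$ is a framed bundle of degree $d+\sum\deg A_i$, and $s:A_1\to L$ equals the first frame vector on $S$. Put $\cW_d:=\Dmod(U^d)^{\fS_d}$. An upper modification of $L$ inherits $s$, so we have a functor
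\[
w_d:\Dmod(\Bun'_d)^\psi\to\cW_d,\qquad w_d(K):=\co(H^dK).
\]
The $\fS_d$-equivariance comes from that of the kernel of $H^d$.

Consider a point of $U^d$ with divisor $\Delta$. The irreducible representations $\Sp_\lambda$ of its stabilizer that occur in $(\C^n)^{\otimes d}$ are indexed by sequences of divisors $0\le\lambda_1\le\dots\le\lambda_n$ with sum $|\lambda|=\Delta$. Call an object of $\cW_d$ \emph{small} if only these representations occur in its fibers.

\begin{Proposition}\label{Orth1}
The functor $w_d$ is an equivalence onto the subcategory of small objects. It has a left adjoint, which is exact up to a shift.
\end{Proposition}
\begin{proof}
\emph{Step 1. The left adjoint.} Let $\Sh_k$ be the stack of framed coherent sheaves of rank $k$. In particular, $\Sh_0$ is the stack of torsion sheaves on $U$. Let $\Sh'_k$ classify such sheaves together with a map from $A_{n-k+1}$ equal to the first frame vector on $S$. This map is automatically injective. Passing to the cokernel $M$ makes $\Sh'_k$ a vector stack over $\Sh_{k-1}$, namely the stack of extensions of $M$ by $A_{n-k+1}(-S)$. For $k\ge2$ its dual classifies maps $A_{n-k+2}\to M$. As in Lemma~\ref{Expansion}, equivariance under the first row of $N^S$ is equivalent to the Fourier transform being supported on $\Sh'_{k-1}$. We get equivalences
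\[
\Dmod(\Sh'_n)^\psi\simeq\Dmod(\Sh'_{n-1})^\psi\simeq\dots\simeq\Dmod(\Sh'_1).
\]

Let $\widetilde\Sh_0$ be the stack of complete flags of torsion sheaves of length $d$. Forget the action of $\fS_d$. By base change, $w_d$ is then the composition of the following functors: the direct image from the open substack $\Bun'_d\subset\Sh'_n$, the above equivalence, the direct image to $\Sh_0$, the inverse image to $\widetilde\Sh_0$, and the direct image to $U^d$. The maps $\Sh'_1\to\Sh_0$ and $\widetilde\Sh_0\to U^d$ are smooth, and $\widetilde\Sh_0\to\Sh_0$ is proper. So the composition has a left adjoint $\Lambda$. Explicitly, $\Lambda(M)$ is a shift of the direct image of $M\otimes\exp(-\Psi(V))$ from the stack of chains of $d$ elementary modifications $V\subset\dots\subset L$, $V\in\fB^0$.

The functor from $\Dmod(U^d)$ to $\Dmod(\Sh_0)$ that occurs in $\Lambda$ is, \'etale locally, parabolic induction for $\mathfrak{gl}(d)$. It is exact by \cite{Gu}. Hence $\Lambda$ is exact up to a shift, and so is $w_d^L(M)=\Lambda(M)^{\fS_d}$.

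\emph{Step 2. The fibers of $w_d$.} Let $Q$ be the stack of embeddings $V\subset L$ with divisor $\Delta$, where $V\in\fB^0$. The kernel of $H^d$ over $\Delta$ is the sheaf $\bigoplus_{|\lambda|=\Delta}IC_\lambda\otimes\Sp_\lambda$ on $Q$. Saturating the flag of $V$ in $L$, we stratify $Q$ by substacks $Q^\kappa$ equipped with maps $Q^\kappa\to\fB^\kappa$. The geometric Casselman--Shalika formula \cite[Theorem~1]{FGV1} says that
\begin{equation}\label{CS}
(Q^\kappa\to\fB^\kappa)_*\bigl(IC_\lambda\otimes\exp(\pm\Psi(V))\bigr)\approx
\begin{cases}\exp(\pm\Psi)&\text{if }\kappa=\lambda,\\0&\text{otherwise.}\end{cases}
\end{equation}
So $w_d(K)$ is small, and the multiplicity space of $\Sp_\lambda$ in its fiber is a shift of $\co_\lambda(K)$. Applying Lemma~\ref{Expansion} with $\ell_1$ the saturation of $s$, we see that $w_d$ is conservative.

\emph{Step 3. The coefficients of $\Lambda(M)$} (cf.\ \cite{Ly}). The complex $\co_\lambda(\Lambda(M))$ is a shift of the integral of $M\otimes\exp(\Psi(L)-\Psi(V))$ over the chains $V\subset\dots\subset L$ such that $V\in\fB^0$, $L\in\fB^\lambda$, and the two maps $A_1\to L$ agree. Stratify this stack by the largest $k$ such that for all $i\le k$ we have $V_i\subset L_i$, and the induced map $A_i\to A_i(\lambda_i)$ is the natural one.

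Let $k<n$. Fix $V_k\subset L_k$ and $V/V_k\subset L/L_k$, with their flags and frames. Extensions of $L/L_k$ by $V_k(-S)$ act on the corresponding fiber of the stratum by simultaneous Baer sum on $V$ and $L$. This action preserves $L/V$ with its flag. It changes $\Psi(L)-\Psi(V)$ by a linear functional, namely by the surjection
\[
\Ext^1(L/L_k,V_k(-S))\to\Ext^1(L/L_k,A_k(-S))=\Hom(A_{k+1},L/L_k)^*
\]
evaluated on the difference of the two maps $A_{k+1}\to L/L_k$. By the choice of $k$, this difference is not zero. So the stratum does not contribute.

On the stratum $k=n$, the divisor of $L/V$ is $|\lambda|$. Hence $\co_\lambda(\Lambda(M))=0$ if the fibers of $M$ over $|\lambda|$ vanish. If $\delta$ is the delta-module at a point over $|\lambda|$, then \eqref{CS} shows that $\co_\lambda(\Lambda(\delta))$ has total dimension $\dim\Sp_\lambda$.

\emph{Step 4.} Let $\delta_\lambda\in\cW_d$ be the object supported over $|\lambda|$ with fiber $\Sp_\lambda$, and put $P_\lambda:=w_d^L(\delta_\lambda)$. By Step 2, $P_\lambda$ corepresents a shift of $\co_\lambda$, and
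\[
\Lambda(\delta)=\bigoplus_{|\kappa|=|\lambda|}P_\kappa^{\oplus\dim\Sp_\kappa}.
\]
Step 3 shows that $P_\lambda\ne0$, and that the identity of $P_\lambda$ accounts for all of $\co_\lambda(\Lambda(\delta))$. Thus $\Hom(P_\lambda,P_\kappa)$ is $\C$ for $\kappa=\lambda$ and is zero otherwise. In other words, the unit $M\to w_dw_d^LM$ is an isomorphism for $M=\delta_\lambda$.

By Step 3, the fiber of the unit over $\Delta$ depends only on the fiber of $M$ over $\Delta$. So the unit is an isomorphism for all small $M$. Since $w_d$ is conservative and takes small values, the counit is an isomorphism too.
\end{proof}

There is a functor $\cW_{d+n}\to\cW_d$ that puts the last $n$ points at $x_0$ and takes the sign component for $\fS_n$. Since $H_{\det}$ at $x_0$ is the inverse image under $L\mapsto L(x_0)$, this functor corresponds under $w_\bullet$ to the restriction along the embedding $\Bun'_d\to\Bun'_{d+n}$, $(L,s)\mapsto(L(x_0),s)$. Inverse images under the maps $\pi_k:(L,s)\mapsto L(-kx_0)$ give
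\begin{equation}\label{defw}
w:\cC^\psi\to\prod_{e\in\Z}\lim_k\Dmod(\Bun'_{e+nk})^\psi\to\cW:=\prod_{e\in\Z}\lim_k\cW_{e+nk}.
\end{equation}

\begin{Corollary}\label{FF}
Both functors in \eqref{defw} are fully faithful.
\end{Corollary}
\begin{proof}
For the second one this is Proposition~\ref{Orth1}. For the first one, write $\Hom$ as a limit over quasi-compact open substacks of the stack of framed bundles. Over each of them, $\pi_k$ is an affine bundle for $k\gg0$.
\end{proof}

\section{Constant terms}\label{CONST}
In this section we describe the $D$-modules that are extended by zero from quasi-compact substacks, and show that Whittaker coefficients detect them.

Consider exact sequences $0\to L_1\to L\to L_2\to0$, where $L$ is a parabolic bundle, and $L_1$ and $L_2$ are non-zero bundles with the induced flags. The \emph{type} $\tau$ of such a sequence consists of the ranks and degrees of $L_1$ and $L_2$, and of the position of $L_1$ relative to the flags. Put $\deg\tau:=\deg L_1$. We call $\tau$ \emph{closed} if $L_{1,x}$ is a member of the flag for all $x\in S$. Let $\Bun_\tau$ be the stack of sequences of type $\tau$. Let $f_\tau$ and $g_\tau$ be the maps sending a sequence to $L$ and to $(L_1,L_2)$, and put $\CT_\tau:=g_{\tau*}f_\tau^!$. Exchanging the summands of a split sequence, we get the opposite type $\tau^-$.

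\begin{Proposition}\label{Braden}
Up to a shift, $\CT_\tau$ is left adjoint to $f_{\tau^-*}g_{\tau^-}^!$.
\end{Proposition}
\begin{proof}
We follow \cite{DG4}. Let $\cU\subset\Bun$ be a quasi-compact open substack. It is enough to work over the pairs with $L_1\oplus L_2\in\cU$, and then all extensions lie in $\cU$. Adding a trivialization over a large multiple of $x_0$, we write $\cU=Z/\Gamma$, where $Z$ is an algebraic space of finite type and $\Gamma$ is a jet group of $G$. Let the multiplicative group act on $Z$ through $\diag(t,\dots,t,1,\dots,1)$.

The fixed locus $Z^0$, the attractor $Z^+$, and the repeller $Z^-$ classify graded and filtered parabolic bundles with compatible trivializations. Let $\Gamma^0$ and $\Gamma^\pm$ be the corresponding subgroups of $\Gamma$. Our stacks are open and closed in $Z^0/\Gamma^0$ and $Z^\pm/\Gamma^\pm$. Braden's theorem for $D$-modules \cite{DG3} gives the required adjunction between $Z$ and $Z^0$, and it is $\Gamma^0$-equivariant. It remains to note that $Z/\Gamma^0\to\cU$ is smooth, and that the fibers of $Z^\pm/\Gamma^0\to Z^\pm/\Gamma^\pm$ are affine spaces.
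\end{proof}

\begin{Definition}
An object $c\in\cC$ is \emph{eventually cuspidal} if it is supported on finitely many components of $\Bun$ and $\CT_\tau(c)=0$ for $\deg\tau\ll0$.
\end{Definition}

Let $0=\theta_0,\theta_1,\dots,\theta_n$ be integers with $2\theta_k-\theta_{k-1}-\theta_{k+1}>\max(0,\deg\Omega(S))$. Consider the quasi-compact open substack of parabolic bundles of degree $\theta_n$ whose rank $k$ subbundles have degree at most $\theta_k$. A finite union of such substacks, lying in distinct components, will be called a \emph{truncation}. Part (a) below follows \cite{DG2,N1}.

\begin{Corollary}\label{Trunc}
{\rm(a)} For a truncation $j:\cU\to\Bun$, the functor $j^*$ has a left adjoint $j_!$. The category $\cC$ is compactly generated, and its compact objects are the objects $j_!c_0$ with $c_0$ compact.

{\rm(b)} An object $c$ is eventually cuspidal if and only if $c=j_!j^*c$ for some truncation.
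\end{Corollary}
\begin{proof}
Let $L\notin\cU$ have degree $\theta_n$. Choose $k$ where the Harder--Narasimhan polygon of $L$ exceeds $\theta$ the most. We get a rank $k$ subbundle $L_1$ of degree greater than $\theta_k$. All its slopes are at least $\theta_k-\theta_{k-1}$, and all slopes of $L_2$ are at most $\theta_{k+1}-\theta_k$.

For a type $\tau$ with $\deg\tau>\theta_k$, these slope conditions define an open set of pairs $(L_1,L_2)$. Let $Z_\tau\subset\Bun_\tau$ be its preimage. Because of the gap between the slopes, $f_\tau$ is a locally closed embedding on $Z_\tau$, and all parabolic extensions of $L_2$ by $L_1$ split. So $g_\tau$ is a unipotent gerbe on $Z_\tau$, and $g_\tau^!$ is an equivalence there. The substacks $Z_\tau$ form a locally finite cover of the complement of $\cU$ in its component.

By Proposition~\ref{Braden}, the direct image from $Z_\tau$ has a left adjoint, given by $\CT_{\tau^-}$. Thus $Z_\tau$ is truncative in the sense of \cite{DG2}. A finite union of truncative substacks is truncative \cite[Section~3.7]{DG2}, and (a) follows.

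Let $c$ be eventually cuspidal, and take $\theta_1,\dots,\theta_{n-1}$ large. Then $c$ is left orthogonal to the direct images from all $Z_\tau$. An object that vanishes on $\cU$ is a limit of finite extensions of such direct images, apart from the components where $c=0$. Hence $c=j_!j^*c$. Conversely, the image of $f_{\tau^-}$ misses $\cU$ when $\deg\tau\ll0$, and then $\CT_\tau\circ j_!=0$ by Proposition~\ref{Braden}.
\end{proof}

\begin{Lemma}\label{CTHecke}
{\rm(a)} Let $\tau$ be closed, with $L_1$ of rank $k$. Then $\CT_\tau(J_\mu c)=0$ if and only if $\CT_{\tau'}(c)=0$, for a closed type $\tau'$ with
\[
\deg\tau'=\deg\tau-\sum_{x\in S}(\mu_{x,1}+\dots+\mu_{x,k}).
\]

{\rm(b)} For any $\tau$ we have $\CT_\tau\approx\CT_{\tau'}\circ T_w$, where $\tau'$ is the closed type with the same ranks and degrees, and $w\in(\fS_n)^S$.
\end{Lemma}
\begin{proof}
(a) We may assume that $\mu$ is dominant. By the Iwahori factorization, every $L'$ in position $\mu$ to $L$ comes from an adapted basis whose first $k$ vectors span $L_1$. So the induced sequence for $L'$ has type $\tau'$, and $(L'_1,L'_2)$ is in position $\mu$ to $(L_1,L_2)$. Conversely, the sequence for $L'$ and the pair $(L_1,L_2)$ determine a unique $L$. By base change, $\CT_\tau\circ J_\mu$ is a shift of $\CT_{\tau'}$ followed by the Wakimoto functor for $GL(k)\times GL(n-k)$. The latter is invertible.

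(b) The flags in the position prescribed by $\tau$ that induce given flags on $L_{1,x}$ and $L_{2,x}$ form a Schubert cell with respect to the unique such flag in the closed position.
\end{proof}

The next statement is close in spirit to Beraldo's geometric Ramanujan theorem \cite{Be2}.

\begin{Proposition}\label{Detect}
If $c$ is eventually cuspidal and $m*c=0$ for all $m\in\cI$, then $c=0$. In particular, $\Av\ne0$.
\end{Proposition}
\begin{proof}
Let $\CT_\tau(c)=0$ for $\deg\tau<d_0$, and suppose that the fiber of $c$ at $L$ is not zero. Proper subbundles of $L$ of degree at least $d_0$ form a bounded family. So the sections of $L(rx_0)$ that lie generically in one of them form a set of dimension at most $(n-1)r+O(1)$. For $r\gg0$, take a section outside this set, and let $\ell_1\subset L$ be the line subbundle it generates. Every proper subbundle containing $\ell_1$ has degree less than $d_0$.

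Choose a frame adapted to $\ell_1$, and pull $c$ back to framed bundles using the flags of $L$ written in this frame. Apply Lemma~\ref{Expansion}. If $k<n$, compute \eqref{nonzero} by integrating first over the framed extensions of $L/L_k$ by a fixed rank $k$ bundle. They form an affine bundle over a fiber of $g_\tau$, where $\deg\tau=\deg L_k<d_0$, and $\Psi_s$ is constant on them. So the integral vanishes.

Let $k=n$. Identify $\ell_1$ generically with $A_1$. The maps $s_i$ then identify $\ell_i$ generically with $A_i$, so $\fB(\gr L)$ maps onto some $\fB^{\lambda,\nu}$. The fibers of this map are orbits of unipotent groups, which change $\Psi_s$ by a character. Hence \eqref{nonzero} is zero unless $\Psi$ is defined on $\fB^{\lambda,\nu}$. In the latter case it is a shift of $\co_{\lambda,\nu}(c)$, which vanishes by Lemma~\ref{ParCoeff}. This is a contradiction.
\end{proof}

We shall also need a finiteness statement.

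\begin{Lemma}\label{Bounded}
Let $\cU$ be a truncation, and let $K\in\Dmod(\cU)$. If the complex $\Hom(c_0,K)$ is bounded below for every compact $c_0$, then $K$ is bounded below.
\end{Lemma}
\begin{proof}
We prove this for all reduced closed substacks of $\cU$ by Noetherian induction. Let $j$ be the embedding of a non-empty open substack, with complement $i$. The functor $i_*$ preserves compactness, so $i^!K$ is bounded below by induction. Then $j_*j^*K$ satisfies the hypothesis, and hence so does $j^*K$.

Adding a level structure at $x_1$ adapted to the flag, we present $\cU$ as a quotient by a connected solvable group. The stabilizers are connected, being groups of units of algebras. By Rosenlicht's cross-section theorem, we can take the open substack to be the classifying stack of a group scheme $T'\ltimes N'$ over a smooth affine variety $Y$, with $T'$ a torus and $N'$ unipotent. Its category of $D$-modules is $\Dmod(Y)\otimes\Dmod(BT')$. Here the functor of global sections over $Y$ is conservative, exact up to a shift, and corepresented by a compact object. So $j^*K$ is bounded below.
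\end{proof}

\section{The spectral decomposition}\label{SPECTRAL}
In this section we prove Theorem~\ref{Action}. As in the argument of Drinfeld and Gaitsgory (see \cite{G2}) and in \cite{Fae}, we test the claim on $D$-modules obtained by localization. The points of $S$ are dealt with by means of Deligne's canonical extension.

\subsection{The diagonal of $\cN$}
Let $\cK$ be the perfect complex on $\cN\times\cN$ given by the logarithmic de Rham cohomology of $E_1^*\otimes E_2$. The relative spectrum of $\Sym\cK^\vee$ classifies horizontal maps $E_1\to E_2$. The two bundles have the same degree, so such a map is an isomorphism if and only if its determinant at $x_0$ is invertible. Thus
\begin{equation}\label{diagonal}
\diag_*O_\cN=(\Sym\cK^\vee)[\det\nolimits^{-1}].
\end{equation}
Filtering by the order of pole, we also see that
\begin{equation}\label{loggen}
F\otimes\cK\simeq F\otimes R\Gamma_{dR}(U,E_1^*\otimes E_2)\quad\text{if $F$ is supported on }\cN_0\times\cN_0.
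\end{equation}
Indeed, the graded pieces of the cone are cones of operators $\res-r$ with $r>0$.

Let $\cS$ be the category of modules over logarithmic differential operators on $(X,S)$. We have tensor functors $R_U\to R(\cS)\to\Qcoh(\cN)\to\cB$.

\begin{Proposition}\label{Epi}
{\rm(a)} The functor $R_U\to\cB$ is an epimorphism.

{\rm(b)} $\Qcoh(\cN)$ is the category of modules over an idempotent algebra $\cR\in R(\cS)$.
\end{Proposition}
\begin{proof}
Let $\phi_1,\phi_2:\Qcoh(\cN)\to\cT$ be tensor functors, and let $E_1,E_2\in\cT\otimes\cS$ be the images of the universal connection. An isomorphism $\phi_1\simeq\phi_2$ is an algebra map $(\phi_1\otimes\phi_2)(\diag_*O)\to1$. By \eqref{diagonal}, this is the same as a map $1\to(\phi_1\otimes\phi_2)\cK$ with invertible determinant, that is, an isomorphism $E_1\simeq E_2$. Isomorphisms of tensor functors on $\Rep(G)$ are the same as isomorphisms of their values on the standard representation. So $R(\cS)\to\Qcoh(\cN)$ is an epimorphism. If the $\phi_i$ factor through $\cB$, then \eqref{loggen} allows us to replace $\cS$ by $\Dmod(U)$. This proves (a).

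The category $R(\cS)$ is a colimit of categories $\Rep(G)^{\otimes I}\otimes(\cS^\vee)^{\otimes J}$, see \cite[Section~8]{AGKRRV}. The category $(\cS^\vee)^{\otimes J}$ is compactly generated by the functionals $R\Gamma(X^J,F\otimes-)$ with $F$ perfect. The transition functors preserve these generators, since $X$ is proper. So $R(\cS)$ is compactly generated and has a compact unit. The generators are dualizable by Serre duality, hence $R(\cS)$ is rigid.

By \eqref{diagonal}, the direct image of any field-valued point of $\cN$ lies in the subcategory generated by the image of $R(\cS)$. Such objects generate $\Qcoh(\cN)$. By the Barr--Beck theorem, $\Qcoh(\cN)$ is the category of modules over a commutative algebra in $R(\cS)$. This algebra is idempotent because the functor is an epimorphism.
\end{proof}

\subsection{Lattices}
Let $\cC'$ be a compactly generated category. Call a functor $\cC'\to\cC'\otimes\cS^{\otimes I}$ a \emph{lattice} if the image of each compact object is compact in $\cC'\otimes\Qcoh(X^I)$ and has nilpotent residues.

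\begin{Lemma}\label{Unique}
For lattices $F_1$, $F_2$ and any objects $c$, $c'$, restriction to $U^I$ induces an isomorphism on $\Hom(F_1c,F_2c')$.
\end{Lemma}
\begin{proof}
We may assume that $c$ is compact. Then $\Hom(F_1c,-)$ commutes with colimits, so we may assume that $c'$ is compact too. Filter the meromorphic extension of $F_2c'$ by the order of pole, one variable at a time. The complex of maps from $F_1c$ to a graded piece is a shifted cone of an operator which is the sum of a non-zero integer and a nilpotent.
\end{proof}

\begin{Lemma}\label{Extend}
The action of $R_U$ on $\cC$ extends to an action of $R(\cS)$ in which finite-dimensional representations act by lattices $H_V^{\log}$.
\end{Lemma}
\begin{proof}
Lattices are stable under composition, under restriction to diagonals, and under taking direct summands. By Lemma~\ref{Unique}, they form full monoidal subcategories of $\End(\cC)\otimes\Dmod(U^I)$, natural in $I$. The functors $H_{\det}^{\pm1}$ extend to $X$. So it is enough to extend $H$ to a lattice.

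Consider the stack of points $y\in X$ and embeddings of parabolic bundles $L\subset L'$ such that $L'^j/L^j\simeq O_y$ for all members of the chain. Both its projections to $\Bun\times X$ are proper. Locally on $\Bun$ it is the product of $\Bun$ with a family over $X$. This family is smooth over $U$ and has the semistable form $t_1\cdots t_n=z$ over $S$. In the definition of $H$, replace the relative de Rham complex by the logarithmic one. In other words, replace the kernel by the zeroth step of its Kashiwara--Malgrange filtration. The new kernel is a perfect complex over differential operators relative to $X$. By properness, it defines a functor $\cC\to\cC\otimes\Qcoh(X)$ that preserves compactness. The fiber of the kernel at $x\in S$ is the sheaf of nearby cycles, on which the residue is nilpotent.
\end{proof}

\subsection{Proof of Theorem~\ref{Action}}
Let $y_1,\dots,y_r\in U$, and put $U':=U-\{y_i\}$. Consider a tensor product $F$ of powers of the flag line bundles at $S$ and of bundles $V_i(L_{y_i})$, where $V_i\in\Rep(G)$. The critically twisted $D$-module $\ind(F)$ on $\Bun$ induced from $F$ is the localization of Verma modules placed at $S$ and Weyl modules placed at the $y_i$. We use the following known fact.

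\begin{Proposition}\label{Opers}
The ring $R$ of functions on an affine scheme of finite type parameterizing opers $\sigma$ on $U'$ acts on $\ind(F)$, and there are $R$-linear isomorphisms
\[
H_V(\ind(F))|_{U'}\simeq\ind(F)\otimes_RV_\sigma.
\]
The fiber of $\ind(F)$ at a point $\sigma$ of $\Spec R$ vanishes unless $\sigma$ has regular singularities, with unipotent monodromy at $S$ and trivial monodromy at the $y_i$.
\end{Proposition}

The first claim is the Hecke property of Beilinson and Drinfeld \cite[Section~5]{BD}. It is local at the point of modification; for level structures see \cite[Section~9]{Fr} and \cite{Zh}. The second claim is the description of the central supports of Verma and Weyl modules \cite{FG1,FG2}. We need no compatibilities between these isomorphisms.

Call $c\in\cC$ \emph{good} if $c\to\cR*c$ is an isomorphism. Good objects are stable under limits and colimits. Let us show that all objects are good.

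\emph{Step 1.} Let $\cS_0\subset\cS$ consist of the complexes whose cohomology sheaves are unions of logarithmic connections of finite rank with nilpotent residues. Restriction identifies $\cS_0$ with the category of ind-lisse regular singular $D$-modules on $U$ with unipotent local monodromy. Call $c$ \emph{lisse} if $H^{\log}_V(c)\in\cC\otimes\cS_0$ for all $V$. The Hecke functors commute, so lisse objects form an $R(\cS)$-submodule, on which the action factors through $R(\cS_0)$.

By \cite[Theorem~8.1.4 and Section~8.3]{AGKRRV}, $R(\cS_0)$ is the category of quasi-coherent sheaves on the stack of these local systems with restricted variation. This stack maps to $\cN$. So $R(\cS)\to R(\cS_0)$ factors through $\Qcoh(\cN)$, and lisse objects are good.

\emph{Step 2.} Let $c$ be a non-zero fiber of $\ind(F)$ at a point $\sigma$ of $\Spec R$. Extend $\sigma$ to a logarithmic connection with nilpotent residues on $S$ and no other poles. Lemma~\ref{Unique}, applied to $S\cup\{y_i\}$, extends the isomorphism of Proposition~\ref{Opers} to an isomorphism $H_V^{\log}(c)\simeq c\boxtimes V_\sigma$ of logarithmic modules for this larger set. Therefore, for compact $c_0\in\cC$, the cohomology sheaves of $\Hom(c_0,H_V^{\log}c)\in\cS$ are sums of copies of $V_\sigma$. So $c$ is lisse. Since $R$ is Noetherian, $\ind(F)$ is generated by its fibers, and hence is good.

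\emph{Step 3.} Let $\xi:\Spec K\to\Bun$ be a field-valued point. The analogue of \eqref{diagonal} for $\Bun$ expresses $\xi_*K$, on its component, through $\det L_{x_0}$ and the symmetric powers of the dual of $R\Hom(L_\xi,L)$, where homomorphisms are parabolic. This dual is generated by the flag line bundles and by the fibers of $L^*$ at field-valued points of $U$. So $\xi_*K$ is generated by bundles $F$ as above, defined over various fields, and $\ind(\xi_*K)$ is good.

For a truncation $j:\cU\to\Bun$, the objects $\ind(\xi_*K)$ with $\xi\in\cU$ generate $j_*\Dmod(\cU)$. Finally, any $c$ is the limit of the objects $j_*j^*c$. Thus $c$ is good.

\emph{Step 4.} We see that $\cC$ is a $\Qcoh(\cN)$-module. The residues act nilpotently on compact objects, so it is a $\cB$-module. The functor $\Av^R$ is conservative on $\cC_u^\psi$. Hence $\cC_u^\psi$ is the category of modules over the monad $\Av^R\Av$ on $\cC$. This monad is $R_U$-linear, so it is $\cB$-linear by Proposition~\ref{Epi}(a). Thus $\cC^\psi_u$ is a $\cB$-module.\qed

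\subsection{The residues}
Call the bundles $V\otimes O$ on $(\fg/G)^S$, where $V$ is a finite-dimensional representation of $G^S$, \emph{free}.

\begin{Proposition}\label{LocGlob}
The actions of free bundles on $\cC^\psi_u$ through $\cZ$ and through $\res^*$ are isomorphic as monoidal functors to the homotopy category of $\cB$-linear endofunctors.
\end{Proposition}
\begin{proof}
The kernel of $H_V$ on $\cC^\psi_u$ is the product of the Satake sheaf with the unit of $\cZ$. The zeroth step of its Kashiwara--Malgrange filtration defines an $R_U$-linear functor $H'_V:\cC_u^\psi\to\cC_u^\psi\otimes\cS$. By the definition of nearby cycles, the fiber of $H'_V$ at $x$ is $Z_V$, and the residue is the logarithm of monodromy. The filtration commutes with convolution with $\Av$ on either side, for the same reason as nearby cycles do. So $H'_V\Av=\Av H_V^{\log}$, and $H'_V$ is a lattice.

The tensor product with the bundle $V_E$ on $\cN\times X$ is another lattice extending $H_V$. By Lemma~\ref{Unique} the two are canonically isomorphic, as $R_U$-linear and hence as $\cB$-linear functors. The tensor structure of the central functor is obtained by extending the fusion isomorphisms from $U$ to the lattices and taking fibers. These extensions are unique, so the tensor structures agree. The same applies to the commutation of the functors at different points of $S$. Finally, morphisms between free bundles are generated by morphisms of representations and by the tautological endomorphisms, and we use Proposition~\ref{Local}(c).
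\end{proof}

The functor $\cZ\to\cI$, $z\mapsto z*\Av$, is $q^*$. Its right adjoint is $m\mapsto m*\Av^L$. Hence
\begin{equation}\label{push}
m*\Av^L(c)=q_*(m)*c\qquad\text{for }m\in\cI,\ c\in\cC_u^\psi.
\end{equation}
The complex $q_*O$ is the Koszul complex of the coefficients of the characteristic polynomials. So Proposition~\ref{LocGlob} gives
\begin{equation}\label{koszul}
\Av\Av^L(c)\simeq O_{\cN_0}\otimes c.
\end{equation}

\section{Second orthogonality relation}\label{SECOND}
In this section we prove Theorem~\ref{WhitTh}. Define $\Gamma:\cB\to\cW$ by
\[
\Gamma(F)_{e,k}:=R\Gamma\bigl(\cN,F\otimes E^{\boxtimes(e+nk)}\otimes(\det E_{x_0})^{-k}\bigr).
\]
The linearity of $\Phi^\psi$ implies that $w=\Gamma\circ\Phi^\psi$ on $\cC_u^\psi$. The next statement is a form of Lysenko's orthogonality relation, cf.\ \cite{AF}.

\begin{Proposition}\label{Orth2}
Let $\sigma$ be a complex point of $\cN_0$, and let $M$ be a complex of vector spaces. For every $F\in\cB$ the map $\Hom(\sigma_*M,F)\to\Hom(\Gamma(\sigma_*M),\Gamma(F))$ is an isomorphism.
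\end{Proposition}
\begin{proof}
We may assume that $M=\C$, and we trivialize $\det\sigma_{x_0}$. Then the components of $\Gamma(\sigma_*\C)$ are $\sigma^{\boxtimes d}$, $d=e+nk$. Let $\cK_\sigma$ be the restriction of $\cK$ to $\sigma\times\cN$. By the K\"unneth formula and \eqref{loggen},
\[
\Hom_{\cW_d}(\sigma^{\boxtimes d},\Gamma(F)_{e,k})=\Hom\bigl(\Sym^d\cK_\sigma^\vee\otimes(\det E_{x_0})^k,F\bigr).
\]
The transition maps are induced by multiplication by $\det$. So the product over $e$ of the limits over $k$ is $\Hom((\Sym\cK_\sigma^\vee)[\det^{-1}],F)$. The map in question is induced by the tautological isomorphism between $\sigma$ and the inverse image of $E$. This is the identification \eqref{diagonal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{WhitTh}]
\emph{Step 1. The left adjoint.} The category $\cB$ is compactly generated by the objects $F\otimes O_{\cN_0}$ with $F$ perfect. The complex $O_{\cN_0}$ is self-dual up to a shift. By \eqref{koszul} and Proposition~\ref{Local}(a),
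\[
\Hom(F\otimes O_{\cN_0},\Phi^\psi c)\approx\co(\Av\Av^R(F^\vee\otimes c))=\Hom(F\otimes\Av P,c).
\]
So $\Phi^\psi$ has a left adjoint, which is linear by rigidity. By Corollary~\ref{FF}, $\Phi^\psi$ is conservative. Thus $\cC_u^\psi$ is the category of modules over an algebra $\cA\in\cB$. We have to show that the unit $\C\to\cA_\sigma$ is an isomorphism at every point $\sigma\in\cN_0$.

\emph{Step 2. Multiplicity one.} Put $c:=(\Phi^\psi)^L(\sigma_*\C)$, so that $\Phi^\psi c=\sigma_*\cA_\sigma$. By Corollary~\ref{FF} and Proposition~\ref{Orth2}, $\Phi^\psi$ induces an isomorphism on $\Hom(c,c')$ for all $c'$. Hence the counit is an isomorphism at $c$. This means that the product $\cA_\sigma\otimes\cA_\sigma\to\cA_\sigma$ is an isomorphism, so $\cA_\sigma$ is either $\C$ or zero.

Let $\Sigma$ be the set of points with $\cA_\sigma\ne0$. It is the union of the supports of the objects $\Phi^\psi(\Av c)$. By Proposition~\ref{Detect} it is not empty.

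\emph{Step 3. $\Sigma$ is a union of connected components of $\cN_0$.} Let $R$ be the local ring of a smooth curve, with uniformizer $t$ and fraction field $K$. Let $\xi:\Spec R\to\cN_0$ be a map, with closed point $\sigma$. It is enough to show that $\sigma\in\Sigma$ if and only if the generic point lies in $\Sigma$.

Suppose that $\sigma\in\Sigma$. Then the unit $R/t^r\to\xi^*\cA\otimes_RR/t^r$ is an isomorphism for all $r$. So no power of $t$ kills the unit of $\xi^*\cA$, and the generic fiber is not zero.

Conversely, suppose that the generic point lies in $\Sigma$. Then $\xi_*K=\Phi^\psi(c_K)$ for some $c_K\in\cC_u^\psi$. Each component of $\Gamma(\xi_*R)\to\Gamma(\xi_*K)$ is, up to a shift, an embedding of small $D$-modules. By Proposition~\ref{Orth1}, $\Gamma(\xi_*R)$ comes from a compatible system of submodules of the objects $\pi_k^!c_K$, each of which is a shifted $D$-module. Over a quasi-compact open substack, $\pi_k$ is an affine bundle for $k\gg0$. A submodule of an inverse image under an affine bundle is the inverse image of a submodule. Therefore, $\Gamma(\xi_*R)=w(c_R)$, where $c_R$ is a submodule of $c_K$ on each component. By Proposition~\ref{Local}(a), $c_R\in\cC_u^\psi$.

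By Corollary~\ref{FF}, $t$ acts on $c_R$, and its cone $c_0$ satisfies $\Gamma(\sigma_*\C)\simeq w(c_0)=\Gamma(\Phi^\psi c_0)$. Proposition~\ref{Orth2} now gives a non-zero map $\sigma_*\C\to\Phi^\psi c_0$. By adjunction, $\sigma\in\Sigma$.

\emph{Step 4. Adding a point.} Let $S'=S\sqcup\{y\}$, and use primes for the objects attached to $S'$. We may assume that $\cN'$ contains the image of $\cN$; let $\epsilon:\cN\to\cN'$ be the natural map. We claim that $\Sigma=\epsilon^{-1}(\Sigma')$.

Let $\pi:\Bun'\to\Bun$ forget the flag at $y$. Giving $V\in\fB^0$ the flag $V_{\bullet,y}$, we identify $\fB^0$ with a stack $\fB^{0,\nu}$ for $S'$, where $\nu_i=i+n(n-i)$ at $y$. By Lemma~\ref{ParCoeff}, $\co(\Av c)\approx\co'(m*\pi^!c)$ for a compact $m\in\cI'$ that comes from the factor at $y$. The functor $\pi^!$ is $R_{U'}$-linear, hence $\cB'$-linear. Therefore,
\begin{equation}\label{level}
\epsilon_*\Phi^\psi(\Av c)\approx\Phi'^\psi(m*\pi^!c).
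\end{equation}
This shows that $\epsilon(\Sigma)\subset\Sigma'$.

The functor $\pi^!\pi_*$ is a convolution at $y$, so $m*\pi^!\pi_*$ is given by a perfect complex $m'$ on the factor $\fn/B$ at $y$. By \eqref{level}, $m'\ne0$, because $\Av\circ\pi_*\ne0$. Choose $\mu$, concentrated at $y$, such that $q_*(m'\otimes O(\mu))\ne0$. The support of this complex is the product of the nilpotent cones at $S$ and of a non-empty closed invariant subset of the nilpotent cone at $y$. The latter contains zero.

Now let $\epsilon(\sigma)\in\Sigma'$, and take $c'$ with $\Phi'^\psi c'=\epsilon(\sigma)_*\C$. Put $c:=\pi_*J_\mu\Av^Lc'$. By \eqref{push}, $m*\pi^!c=q_*(m'\otimes O(\mu))*c'$. Represent $q_*(m'\otimes O(\mu))$ by a finite complex of free bundles. By Proposition~\ref{LocGlob}, its action on $c'$ is computed by its fiber at the residues of $\epsilon(\sigma)$, which is not acyclic. So the right-hand side of \eqref{level} is non-zero and is generated by $\epsilon(\sigma)_*\C$. Thus $\sigma\in\Sigma$.

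\emph{Step 5. Connectedness.} Let $\sigma_0\in\Sigma$, and let $\sigma_1$ be any point of $\cN_0$. Their monodromies are tuples of matrices satisfying $\prod[a_i,b_i]\prod_{x\in S}v_x=1$ with $v_x$ unipotent. Join the two tuples by a path that keeps the $v_x$ unipotent and ignores the relation. The left-hand side of the relation describes a based loop in $SL(n,\C)$.

The group of based loops is connected, so it is generated by small loops. Nilpotent matrices span $\mathfrak{sl}(n)$, so a small loop is a product of based loops of unipotent matrices. Hence we can restore the relation by adding finitely many punctures, whose monodromy is unipotent along the path and trivial at its ends. By the Riemann--Hilbert correspondence, $\sigma_0$ and $\sigma_1$ lie in one connected component of $\cN'_0$ for some $S'\supset S$. Steps 3 and 4 give $\sigma_1\in\Sigma$. Thus $\Phi^\psi$ is an equivalence.

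\emph{Step 6.} The $\cB$-linear endofunctors of $\cC^\psi_u$ now form the category $\cB$. By Proposition~\ref{LocGlob}, both actions take free bundles to vector bundles on the formal neighborhood of $\cN_0$. Since $\cN$ is smooth, such bundles have no negative $\Ext$ groups. So the isomorphism of that proposition lifts uniquely to an isomorphism of monoidal DG functors. Perfect complexes on $(\fg/G)^S$ form the idempotent completion of the category of finite complexes of free bundles. Hence the two actions of $\cZ$ agree.
\end{proof}

\section{Compact objects}\label{COMPACT}
In this section we prove Theorem~\ref{CompactTh}. We identify $\cC^\psi_u$ with $\cB$, so that $\Av=p_*\Phi$.

\begin{Lemma}\label{Tempered}
The functor $\Phi$ has a fully faithful left adjoint. Hence $\Phi\Phi^R=1$.
\end{Lemma}
\begin{proof}
The objects $O(\mu)\otimes p^*F$, $F\in\cB$, generate $\Qcoh(\cM)$. The left adjoint is defined on them, and equals $J_\mu\Av^LF$. It remains to check that the unit $p^*F\to\Phi(\Av^LF)$ is an isomorphism. Applying $p_*(m\otimes-)$, we get the map $q_*(m)*F\to m*\Av^LF$, which is the isomorphism \eqref{push}.
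\end{proof}

\begin{Lemma}\label{Finite}
{\rm(a)} The functor $\Phi$ takes compact objects to coherent complexes. The functors $T_w$ preserve $\Coh(\cM)$.

{\rm(b)} If $F$ is bounded below, then $\Phi^RF$ is bounded below on each truncation.

{\rm(c)} For a truncation $j:\cU\to\Bun$ there is a constant $b$ with the following property. If $c_0\in\Dmod(\cU)$ is compact and lies in degrees $\ge0$, then $\Phi(j_!c_0)$ lies in degrees $\ge-b$.
\end{Lemma}
\begin{proof}
(a) Since $\cM$ is closed in a bundle of flags over $\cN$, a complex $F$ is coherent if all $p_*(O(\mu)\otimes F)$ are perfect. In that case $p_*(m\otimes F)$ is perfect for every perfect $m$. Now use \eqref{defPhi} and the fact that $\Av$ and $T_w$ preserve compactness.

(b) By (a), $\Hom(j_!c_0,\Phi^RF)=\Hom(\Phi(j_!c_0),F)$ is bounded below for compact $c_0$. Apply Lemma~\ref{Bounded}.

(c) Let $Y\to\cM$ be a smooth affine cover. Verdier duality $\mathbb D$ identifies $\Dmod(\cU)$ with its dual category \cite{DG1}. So there is $K\in\Dmod(\cU)$ such that $R\Gamma(Y,\Phi(j_!c_0))=\Hom(\mathbb Dc_0,K)$ for compact $c_0$. By (a) and Lemma~\ref{Bounded}, $K$ is bounded below. It remains to note that $\mathbb D$ has finite amplitude.
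\end{proof}

\begin{Proposition}\label{Key}
If $F\in\Coh(\cM)$, then $\Phi^RF$ is eventually cuspidal.
\end{Proposition}
\begin{proof}
The complex $\iota_*F$ on $\cF$ is perfect and supported over $\cN_0$. So $\iota^!\iota_*F$ lies in the thick subcategory generated by the objects $O(\mu)\otimes p^!F'$ with $F'\in\cB$ compact. The functor $\Phi^R$ takes these objects to $J_\mu\Av^RF'\approx J_\mu\Av^LF'$. Hence $c_1:=\Phi^R(\iota^!\iota_*F)$ is compact. By Corollary~\ref{Trunc}, there is $d_0$ such that $\CT_\tau(c_1)=0$ for $\deg\tau<d_0$.

Put $F_0:=F$, and let $F_{k+1}$ be the fiber of $F_k\to\iota^!\iota_*F_k$. The functor $\iota_*\iota^!$ is the tensor product with the Koszul complex $O\to\cV\to\Lambda^2\cV\to\cdots$. The map $\iota_*F_k\to\iota_*\iota^!\iota_*F_k$ is split by the counit. Therefore,
\[
\iota_*F_k\simeq\iota_*F\otimes Q^{\otimes k},\qquad Q:=(\cV\to\Lambda^2\cV\to\cdots),
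\]
where $\cV$ is placed in degree two. We draw two conclusions. First, $\bigoplus_kF_k[2k]$ is bounded below. Second, by \eqref{weights}, the cone of $\Phi^RF_k\to\Phi^RF$ is a finite extension of shifts of objects $J_\mu c_1$, where $\mu$ is a sum of positive roots.

For such $\mu$, all partial sums $\mu_{x,1}+\dots+\mu_{x,i}$ are non-negative. Let $\tau$ be closed, with $\deg\tau<d_0$. Lemma~\ref{CTHecke}(a) gives $\CT_\tau(J_\mu c_1)=0$, so
\[
\CT_\tau(\Phi^RF)\simeq\CT_\tau(\Phi^RF_k)\quad\text{for all }k.
\]
By Lemma~\ref{Finite}(b), on each truncation $\Phi^RF_k$ lies in degrees at least $2k$ minus a constant. The map $g_\tau$ is of finite type, so the same holds for $\CT_\tau(\Phi^RF_k)$ on each quasi-compact open substack. Letting $k$ grow, we get $\CT_\tau(\Phi^RF)=0$.

These functors $J_\mu$ preserve the degree of the bundle. So the same argument shows that $\Phi^RF$ vanishes on the components where $c_1$ does. Finally, for the types that are not closed, apply the above to the finitely many coherent complexes $T_wF$, $w\in(\fS_n)^S$, and use Lemma~\ref{CTHecke}(b).
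\end{proof}

\begin{proof}[Proof of Theorem~\ref{CompactTh}]
\emph{Step 1. Full faithfulness.} Let $c$ be compact. By Corollary~\ref{Trunc}, Lemma~\ref{Finite}(a), and Proposition~\ref{Key}, the cone of $c\to\Phi^R\Phi c$ is eventually cuspidal. By Lemma~\ref{Tempered} it is killed by $\Phi$, and so by all $m\in\cI$. Proposition~\ref{Detect} shows that the cone is zero. Thus $\Phi$ is fully faithful on compact objects.

In particular, $\Ext^i(\Phi c,\Phi c)=\Ext^i(c,c)$. This group vanishes for $i\gg0$, since $c$ is extended from a compact object on a truncation \cite{DG1}. So the classes $u_j$ act nilpotently, and $\Phi c\in\Coh_\Nilp(\cM)$. It follows also that the images of compact objects form a thick subcategory.

\emph{Step 2. Chern classes.} Let $\varpi:\widetilde\Bun\to\Bun$ be the torsor of bases of the graded pieces of the flag at $x_1$, and put $\kappa:=\varpi_*\varpi^!$. Up to a shift, $\kappa$ is the composition of the cones of the Chern classes $u'_1,\dots,u'_n:1\to1[2]$. The stack $\widetilde\Bun$ has unipotent stabilizers, so coherent $D$-modules on its quasi-compact open substacks are compact \cite[Section~10]{DG1}. Since $\kappa\approx\varpi_!\varpi^!$, the functor $\kappa$ takes coherent complexes on a truncation to compact ones.

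The classes $u'_j$ come from the affine Hecke category. So they act on $\Qcoh(\cM)$ through the Hochschild cohomology of $\fn/B$ relative to $\fg/G$. The latter has a filtration with associated graded
\[
R\Gamma\bigl(B,\Sym(\fn^*\oplus\fg/\fb[-1]\oplus\fg/\fn[-2])\bigr).
\]
All non-zero weights here, including those in the Chevalley complex of $\fn$, have the same sign. So only $\Sym(\fb/\fn[-2])$ contributes, and this is the algebra generated by the $u_j$. Thus each $u'_j$ acts as a linear combination of $u_1,\dots,u_n$. It follows that any $F\in\Coh_\Nilp(\cM)$ lies in the thick subcategory generated by $\kappa F$.

\emph{Step 3. Essential surjectivity.} Let $F\in\Coh_\Nilp(\cM)$. By Proposition~\ref{Key}, Corollary~\ref{Trunc}(b), and Lemma~\ref{Finite}(b), we have $\Phi^RF=j_!c_0$, where $c_0$ is a bounded below complex on a truncation. Write $c_0$ as a filtered colimit of coherent complexes $c_i$ that are uniformly bounded below. Then
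\[
\kappa F=\Phi(j_!\kappa c_0)=\operatorname*{colim}_i\Phi(j_!\kappa c_i).
\]
The objects $j_!\kappa c_i$ are compact, and by Lemma~\ref{Finite}(c) their images are uniformly bounded below. Since $\kappa F$ is coherent, it is a direct summand of one of these images. By Steps 1 and 2, $F$ is the image of a compact object.
\end{proof}

\end{document}
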